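\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Coh}{Coh}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
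\newcommand{\tDH}{\widetilde{DH}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Double Hall algebras in arbitrary dimension]{Double Hall algebras and
derived equivalences in arbitrary homological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We define a double Hall algebra for every abelian category with finite total
Ext groups, and prove that it is invariant under all derived equivalences. It
is the reduced Drinfeld double when the category is hereditary, and
Bridgeland's algebra when the category has enough projectives and finite global
dimension. This removes the hereditary hypothesis from Cramer's theorem
(\cite{Cr,BP}) and extends Gorsky's tilting invariance theorem (\cite{Go1}) to
arbitrary derived equivalences. The proof rests on an associative Hall algebra
that exists for every triangulated category with finite Hom sets.

\section{Introduction}

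Let $\cA$ be an abelian category whose groups $\Hom$ and $\Ext^1$ are finite.
(Categories are assumed to be essentially small, except for derived categories
of dg modules.) The Hall algebra of $\cA$ has a basis indexed by the
isomorphism classes of objects, and in one normalization its product is
\[
[A][B]=\frac1{|\Hom(A,B)|}\sum_{\delta\in\Ext^1(A,B)}[E_\delta],
\]
where $E_\delta$ is the middle term of $\delta$. Ringel (\cite{Ri}) obtained the
positive part of a quantum group from a twist of this product. For hereditary
$\cA$, the work of Green (\cite{Gr}) and Xiao (\cite{X}) allows one to join two
copies of the twisted algebra and the group algebra of $K_0(\cA)$ into a reduced
Drinfeld double. For a Dynkin quiver this is the whole quantum group.

Reflection functors induce isomorphisms of these doubles (\cite{SV,XY}), and
Burban and Schiffmann (\cite{BS}) found the same behavior for elliptic curves.
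In answer to a conjecture of Schiffmann (\cite{Sc}), Cramer's theorem
(\cite{Cr}) states that derived equivalent hereditary categories have isomorphic
doubles, provided that their Grothendieck groups satisfy a positivity condition.
Burban and Perniok (\cite{BP}) recently showed that a counting formula used in
that proof is false. They gave a corrected proof for length categories, and for
certain equivalences out of categories of coherent sheaves on non-commutative
curves.

Green's coproduct is not compatible with the product in higher homological
dimension. However, Bridgeland (\cite{Br}) defined an algebra of $2$-periodic
complexes for categories with enough projectives and finite global dimension,
and it agrees with the double in the hereditary case (\cite{Ya}). Gorsky
(\cite{Go1}) took up the problem of its derived invariance, and proved
invariance under tilting modules and under equivalences induced by exact
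functors of exact categories. Lu and Peng (\cite{LP}) treated hereditary
categories without projectives, and compared their doubles with Bridgeland's
algebra when there is a tilting object. Zhang (\cite{Zh}) and Chen, Lu and Ruan
(\cite{CLR}) described the hereditary double through the root category. Gorsky
and Haiden (\cite{GH}) gave an intrinsic, and hence derived invariant,
construction for dg categories that are Calabi--Yau of odd dimension.

Here we assume only what is needed to define the Euler form.

\begin{definition}
An abelian category $\cA$ is \emph{Ext-finite} if the group
$\bigoplus_i\Hom_{D^b(\cA)}(A,B[i])$ is finite for all $A,B\in\cA$.
\end{definition}

Examples include the categories considered in \cite{Cr} and \cite{BP}, modules
over a finite-dimensional $\mathbb F_q$-algebra of finite global dimension, and
coherent sheaves on any smooth projective variety over $\mathbb F_q$. No ground
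field is required. We fix a real number $q>1$, equal to the order of the ground
field if one is given, and put $v=\sqrt q$. For a finite abelian group $V$ we
write $\dim V=\log_q|V|$. The Euler form on $K_0(\cA)$ is
$\eu AB=\sum_i(-1)^i\dim\Hom(A,B[i])$. All Hall algebras are over $\mathbb C$.

In Section 5 we attach to an Ext-finite category $\cA$ an associative algebra
$\tDH_\cA$ and a central quotient $DH_\cA$. The latter has a basis indexed by
pairs consisting of an element of $K_0(\cA)$ and an isomorphism class in the
root category of $\cA$. Among the basis elements are $k_\alpha$ for
$\alpha\in K_0(\cA)$ and $x_A^\pm$ for $A\in\cA$. Our main result is the
following.

\begin{theorem}\label{main}
Let $\cA$ and $\cB$ be Ext-finite abelian categories.
\begin{enumerate}
\item For every exact equivalence $F:D^b(\cA)\to D^b(\cB)$ there are algebra
isomorphisms $\tDH_\cA\to\tDH_\cB$ and $F_*:DH_\cA\to DH_\cB$ that carry basis
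elements to basis elements. We have $F_*(k_\alpha)=k_{F\alpha}$, and if
$F(A)\cong B[n]$ with $A\in\cA$ and $B\in\cB$, then
\begin{equation}\label{formula}
F_*(x_A^\pm)=v^{n\eu BB}\,x_B^{\pm\epsilon}\,k_B^{\pm\epsilon n},
\qquad\epsilon=(-1)^n.
\end{equation}
\item If $\cA$ is hereditary, then $DH_\cA$ is the reduced Drinfeld double of the
extended Ringel--Hall algebra of $\cA$.
\item If $\cA$ is $\mathbb F_q$-linear with enough projectives and finite global
dimension, then $\tDH_\cA$ is Bridgeland's algebra and $DH_\cA$ is its reduced
version.
\end{enumerate}
\end{theorem}

Parts (1) and (2) contain the theorem of \cite{Cr,BP}, with the same formula,
and with no positivity condition on $\cA$ and no restriction on $F$. Parts (1)
and (3) solve the problem raised in \cite{Go1}. Outside the hereditary case we do
not claim that $DH_\cA$ is the double of a bialgebra, and our construction of
$F_*$ involves the choice of a dg model.

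The associativity of these algebras comes from a result of independent interest.
For a triangulated category $\cT$, let $\md\cT$ be the abelian category of
finitely presented contravariant functors on $\cT$.

\begin{theorem}\label{tri}
Let $\cT$ be any triangulated category with finite Hom sets. There is a canonical
associative unital algebra $H(\cT)$ with basis $[\gamma,X]$, where
$\gamma\in K_0(\md\cT)$ and $X$ runs over the isomorphism classes of $\cT$, in
which
\[
[0,X][0,Y]=\sum_{\delta:X\to Y[1]}[\im\Hom(-,\delta),\ \cone(\delta)[-1]].
\]
The elements $[\gamma,0]$ span a quantum torus, over which the elements $[0,X]$
are a basis. Fully faithful exact functors induce algebra homomorphisms.
\end{theorem}

Earlier constructions assume that $\Hom(X,Y[i])=0$ for $i\ll0$ (\cite{To,XX}),
or that $\cT$ is odd periodic (\cite{XC}) or odd Calabi--Yau (\cite{GH}), or
else they depend on a presentation of $\cT$, such as a Hom-finite Frobenius
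model (\cite{Go2}).

Several ingredients are borrowed. The scheme of the count in Section 2, which
rotates triangles and compares homotopy cartesian squares, is that of Peng--Xiao
(\cite{PX}) and Xiao--Xu (\cite{XX}). The idea of adjoining a torus that records
images of differentials comes from \cite{Br,Go2}. The identities \eqref{g} below
extend a formula proved for hereditary categories in \cite[\S2]{CLR}. What we add
is a count with values in $K_0(\md\cT)$, which needs no vanishing hypothesis, and
the use of lattices over $\Z[u]$ to normalize it and to compare two hearts.

\section{Counting triangles}

In this section and the next, $\cT$ is a triangulated category with finite Hom
sets. We use the following results of Freyd (see \cite[Ch.~5]{Ne}). The category
$\md\cT$ is abelian, and the Yoneda embedding $\cT\subset\md\cT$ is
cohomological. Objects of $\cT$ are both projective and injective in $\md\cT$.
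Every object of $\md\cT$ is the cokernel of a morphism of $\cT$, and also the
image of one. Every cohomological functor on $\cT$ extends to an exact functor on
$\md\cT$. Since its Hom sets are finite, $\md\cT$ is a Krull--Schmidt category.

Put $\Gamma=K_0(\md\cT)$, and let $S$ be the split Grothendieck group of $\cT$.
The shift acts on both groups. The rules
\[
l_I(Z)=\dim\Hom(Z,I),\qquad r_I(Z)=\dim\Hom(I,Z)\qquad(I\in\md\cT,\ Z\in\cT)
\]
define biadditive maps $\Gamma\times S\to\mathbb R$. For a morphism $f$ of $\cT$,
we write $[f]\in\Gamma$ for the class of its image, and $l_f,r_f$ for
$l_{[f]},r_{[f]}$. Thus $l_f(Z)$ and $r_f(Z)$ are the dimensions of the images of
$\Hom(Z,f)$ and $\Hom(f,Z)$. Given $\delta:X\to Y[1]$, choose an exact triangle
$Y\to E_\delta\to X\xrightarrow{\delta}Y[1]$ and set
\[
\partial\delta=X+Y-E_\delta\in S.
\]

\begin{lemma}\label{square}
Let $G\xrightarrow{(a,b)^T}M\oplus Y\xrightarrow{(c,d)}E\xrightarrow{t}G[1]$ be an
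exact triangle. Then $\cone(b)\cong\cone(c)$ and $\cone(a)\cong\cone(d)$, and there
are exact sequences in $\md\cT$
\[
0\to\Coker b\to\Coker c\to\im t\to0,\qquad 0\to\Coker a\to\Coker d\to\im t\to0.
\]
\end{lemma}

\begin{proof}
The octahedral axiom for $M\to M\oplus Y\to E$ gives an exact triangle
$Y\to\cone(c)\to G[1]\to Y[1]$ whose last map is $\pm b[1]$. Hence
$\cone(c)\cong\cone(b)$. The map $Y\to\Coker c$ induced by $d$ has kernel $\im b$,
by exactness at $M\oplus Y$, and has cokernel $\Coker(c,d)=\im t$. The other two
assertions follow by symmetry.
\end{proof}

\begin{lemma}\label{balance}
The rule $[\delta]\mapsto\partial\delta$ defines a homomorphism
$\partial:\Gamma\to S$. For all $\gamma,\gamma'\in\Gamma$,
\begin{equation}\label{bal}
r_\gamma\big((\partial\gamma')[1]\big)=l_{\gamma'}(\partial\gamma).
\end{equation}
\end{lemma}

\begin{proof}
For $I=\im\delta$ there is an exact sequence
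$0\to I[-1]\to Y\to E_\delta\to X\to I\to0$. If $I$ is also the image of
$\delta':X'\to Y'[1]$, then Schanuel's lemma gives
\[
I[-1]\oplus Y'\oplus E_\delta\oplus X'\cong I[-1]\oplus Y\oplus E_{\delta'}\oplus X.
\]
Cancelling $I[-1]$, we see that $\partial\delta$ depends only on $I$. Call it
$\partial I$.

Let $0\to I'\to I\to I''\to0$ be exact. Write $I=\Coker(c:M\to E)$, choose an
epimorphism $Y\to I'$ with $Y\in\cT$, and lift $Y\to I$ to $d:Y\to E$. Complete
$(c,d)$ to a triangle as in Lemma \ref{square}. The first exact sequence of that
lemma is then isomorphic to the given one. If $Z[1]$ is the common cone of $b$ and
$c$, then
\[
\partial I=E+Z-M,\qquad\partial I'=Y+Z-G,\qquad\partial I''=E+G-M-Y.
\]
So $\partial I=\partial I'+\partial I''$.

To prove \eqref{bal}, let $I$ and $J$ be the images of $\delta:X\to Y[1]$ and
$\delta':X'\to Y'[1]$, and put $\chi=\sum_{n=0}^2(-1)^n\dim\Ext^n_{\md\cT}(I,J)$.
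Apply $\Hom(-,J)$ to the projective resolution
$\cdots\to X[-1]\to Y\to E_\delta\to X$ of $I$. The alternating sum of the
dimensions of the first three terms is $\chi$ plus the dimension of the image of
the third differential. That is,
\[
l_J(\partial I)=\chi+\dim\big(\delta'\circ\Hom(Y,X')\circ\delta[-1]\big).
\]
Applying $\Hom(I,-)$ to the injective resolution
$Y'[1]\to E_{\delta'}[1]\to X'[1]\to Y'[2]\to\cdots$ of $J$ gives in the same way
\[
r_I((\partial J)[1])=\chi+\dim\big(\delta'[1]\circ\Hom(Y[1],X'[1])\circ\delta\big).
\]
The shift identifies the two groups on the right.
\end{proof}

For $f:A\to B$, let $n(f)$ be the cardinality of the orbit of $f$ under
$\Aut A\times\Aut B$. When the three vertices are fixed, the isomorphism class of an
exact triangle determines, and is determined by, the orbit of any one of its three
maps. The next lemma is a form of the derived Riedtmann formula
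(cf.\ \cite[\S2]{XX}).

\begin{lemma}\label{orbit}
For an exact triangle $Y\xrightarrow{i}E\xrightarrow{p}X\xrightarrow{\delta}Y[1]$,
\begin{align}
\frac{n(\delta)}{n(i)}&=\frac{|\Aut X|}{|\Aut E|}\,q^{r_p(E)-l_p(X)},\label{R1}\\
\frac{n(\delta)}{n(p)}&=\frac{|\Aut Y|}{|\Aut E|}\,q^{l_i(E)-r_i(Y)},\label{R2}\\
\frac{n(p)}{n(i)}&=\frac{|\Aut X|}{|\Aut Y|}\,q^{l_\delta(Y[1])-r_\delta(X)}.\label{R3}
\end{align}
The right hand side of \eqref{R3} is also equal to
$|(\Aut X)\,p|\,/\,|i\,(\Aut Y)|$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the automorphism group of the triangle, and put
$e=|p\circ\Hom(X,E)\circ p|$. By TR3 and the five lemma, $\Omega$ surjects onto the
stabilizer of $i$, and the kernel is in bijection with
$\{z\in\End X:\delta z=0,\ zp=0\}$. The first condition says that $z$ lies in
$p\circ\Hom(X,E)$, a group of order $q^{l_p(X)}$. On this group the map
$z\mapsto zp$ has image of order $e$, so the kernel has order $q^{l_p(X)}/e$.
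Likewise $\Omega$ surjects onto the stabilizer of $\delta$, with kernel in bijection
with $\{z\in\Hom(X,E)\circ p:pz=0\}$, which has order $q^{r_p(E)}/e$. Therefore
\[
n(i)=\frac{|\Aut Y||\Aut E|\,q^{l_p(X)}}{e\,|\Omega|},\qquad
n(\delta)=\frac{|\Aut X||\Aut Y|\,q^{r_p(E)}}{e\,|\Omega|}.
\]
This proves \eqref{R1}. Equations \eqref{R2} and \eqref{R3} are \eqref{R1} for the
two rotations of the triangle.

For fixed $E$, completion to a triangle gives an $\Aut E$-equivariant bijection
between maps out of $E$, up to isomorphism of the target, and maps into $E$, up to
isomorphism of the source. So the orbit of $p$ consists of some number of
$\Aut X$-orbits of equal size, and the orbit of $i$ consists of the same number of
$\Aut Y$-orbits of equal size. The last assertion follows.
\end{proof}

\begin{proposition}\label{count}
For all $X,Y,Z,M\in\cT$, the following identity holds in the group algebra of
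$\Gamma$, whose basis we denote by $\mathbf e^\gamma$:
\begin{equation}\label{key}
\sum_{\delta:X\to Y[1]}\ \sum_{\substack{\eta:E_\delta\to Z[1]\\E_\eta\cong M}}
q^{r_\delta(Z[1])}\,\mathbf e^{[\delta]+[\eta]}
=\sum_{\varepsilon:Y\to Z[1]}\
\sum_{\substack{\theta:X\to E_\varepsilon[1]\\E_\theta\cong M}}
q^{l_\varepsilon(X)}\,\mathbf e^{[\varepsilon]+[\theta]}.
\end{equation}
\end{proposition}

\begin{proof}
Name the maps in the four triangles as follows:
\begin{align*}
&Y\xrightarrow{d}E\xrightarrow{p}X\xrightarrow{\delta}Y[1],&
&Z\xrightarrow{j}M\xrightarrow{c}E\xrightarrow{\eta}Z[1],\\
&Z\xrightarrow{i}G\xrightarrow{b}Y\xrightarrow{\varepsilon}Z[1],&
&G\xrightarrow{a}M\xrightarrow{p'}X\xrightarrow{\theta}G[1].
\end{align*}
Each summand of \eqref{key} depends only on the orbits of the two maps involved. We
may therefore use \eqref{R1} to replace the sums over $\delta$ and $\theta$ by sums
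over $d$ and $a$, and \eqref{R2} to replace the sums over $\eta$ and $\varepsilon$ by
sums over $c$ and $b$. After removing the common factor
$|\Aut X||\Aut Z|/|\Aut M|$, the two sides become
\[
\sum_{[E]}\sum_{(c,d)}\frac{q^{\lambda}\,\mathbf e^{[\delta]+[\eta]}}{|\Aut E|}
\qquad\text{and}\qquad
\sum_{[G]}\sum_{(a,b)}\frac{q^{\mu}\,\mathbf e^{[\varepsilon]+[\theta]}}{|\Aut G|}.
\]
Here $b$ and $c$ run over maps with cone $Z[1]$, $a$ and $d$ run over maps with cone
$X$, and
\begin{align*}
\lambda&=r_\delta(Z[1])+r_p(E)-l_p(X)+l_j(M)-r_j(Z),\\
\mu&=l_\varepsilon(X)+r_{p'}(M)-l_{p'}(X)+l_i(G)-r_i(Z).
\end{align*}

By Lemma \ref{square}, completion to a triangle
$G\to M\oplus Y\to E\xrightarrow{t}G[1]$ matches the $\Aut E$-orbits of pairs $(c,d)$
in the first sum with the $\Aut G$-orbits of pairs $(a,b)$ in the second. For
matching orbits, that lemma gives $[\eta]=[\varepsilon]+[t]$ and $[p]=[p']+[t]$. The
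four triangles give
\begin{equation}\label{compl}
[p]+[\delta]=[p']+[\theta]=[1_X],\qquad[i]+[\varepsilon[-1]]=[j]+[\eta[-1]]=[1_Z].
\end{equation}
Hence $[\theta]=[\delta]+[t]$ and $[i]=[j]+[t[-1]]$. In particular
$[\delta]+[\eta]=[\varepsilon]+[\theta]$. By the last assertion of Lemma \ref{orbit},
matching orbits contribute equally provided that
\[
\kappa:=\lambda-\mu+l_t(G[1])-r_t(E)
\]
is zero. Substituting for $[p]$ and $[i]$, we find
\begin{align*}
\kappa&=r_\delta(Z[1])+r_t(Z[1])-l_\varepsilon(X)-l_t(X)+r_{p'}(E-M)+l_j(M-G)\\
&=r_\theta(Z[1])-l_\eta(X)+r_{p'}(E-M)+l_j(M-G).
\end{align*}
By \eqref{compl}, both $r_\theta(Z[1])+r_{p'}(Z[1])$ and $l_\eta(X)+l_j(X[-1])$ are
equal to $\dim\Hom(X,Z[1])$. Thus
\[
\kappa=l_j(X[-1]+M-G)-r_{p'}(Z[1]+M-E)=l_j(\partial p')-r_{p'}((\partial j)[1]),
\]
which vanishes by \eqref{bal}.
\end{proof}

\section{Hall algebras of triangulated categories}

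\begin{definition}
A \emph{weighting} of $\cT$ consists of an abelian group $\Lambda$, a homomorphism
$\rho:\Gamma\to\Lambda$, and a real-valued biadditive form $w$ on $\Lambda\oplus S$,
such that for every morphism $\delta$ and every $z=(\nu,Z)$,
\begin{equation}\label{weight}
w\big((\rho[\delta],-\partial\delta),z\big)=r_\delta(Z[1]),\qquad
w\big(z,(\rho[\delta],-\partial\delta)\big)=l_\delta(Z).
\end{equation}
\end{definition}

\begin{proposition}\label{assoc}
Given a weighting, consider the vector space with basis $[\lambda,X]$, where
$\lambda\in\Lambda$ and $X$ runs over the isomorphism classes of $\cT$. The product
\begin{equation}\label{prod}
[\lambda,X][\mu,Y]=q^{w((\lambda,X),(\mu,Y))}
\sum_{\delta:X\to Y[1]}[\lambda+\mu+\rho[\delta],E_\delta]
\end{equation}
makes it an associative algebra with unit $[0,0]$.
\end{proposition}

\begin{proof}
Let $x=(\lambda,X)$, $y=(\mu,Y)$ and $z=(\nu,Z)$. The term of \eqref{prod} indexed
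by $\delta$ has class $x+y+(\rho[\delta],-\partial\delta)$ in $\Lambda\oplus S$. Put
$W=w(x,y)+w(x,z)+w(y,z)$. Then \eqref{weight} gives
\begin{align*}
([x][y])[z]&=q^W\sum_{\delta,\eta}q^{r_\delta(Z[1])}
[\lambda+\mu+\nu+\rho([\delta]+[\eta]),E_\eta],\\
[x]([y][z])&=q^W\sum_{\varepsilon,\theta}q^{l_\varepsilon(X)}
[\lambda+\mu+\nu+\rho([\varepsilon]+[\theta]),E_\theta].
\end{align*}
These agree by Proposition \ref{count}. The assertion about the unit is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tri}]
Take $\Lambda=\Gamma$, $\rho=\mathrm{id}$, and
\[
w_\cT\big((\gamma,X),(\gamma',Y)\big)=r_\gamma(Y[1])+l_{\gamma'}(X+\partial\gamma).
\]
The first equation of \eqref{weight} is immediate, and the second follows from
\eqref{bal}. Let $H(\cT)$ be the resulting algebra. The product
$[\gamma,0][\gamma',X]$ is a non-zero multiple of $[\gamma+\gamma',X]$, which gives
the assertion about the torus. A fully faithful exact functor induces homomorphisms
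on $\Gamma$ and $S$ compatible with $\partial$, $l$ and $r$. It therefore preserves
\eqref{prod}.
\end{proof}

\begin{remark}
The algebra $H(\cT)$ is graded by $\deg[\gamma,X]=X+\partial\gamma\in S$. For any
weighting, the difference between $w_\cT$ and the pullback of $w$ factors through
$\deg$ in each variable, by \eqref{weight}. So $[\gamma,X]\mapsto[\rho\gamma,X]$ is
a homomorphism from the twist of $H(\cT)$ by a bicharacter of $S$. Both algebras in
Theorem \ref{main} are quotients of such twists. So is To\"en's algebra when it is
defined: take $\Lambda=0$ and $w(X,Y)=-\sum_{i\le0}(-1)^i\dim\Hom(X,Y[i])$.
\end{remark}

\section{Root categories and lattices}

Let $\cA$ be Ext-finite and put $D=D^b(\cA)$. Choose an enhancement of $D$, that is,
a small pretriangulated dg category $\cC$ over $\Z$ with an exact equivalence
$H^0(\cC)\simeq D$. Section 6 will show that this choice does not affect the
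resulting algebras. We identify $D$ with its essential image in the derived category
$\mathcal D(\cC)$ of dg modules.

Let $u$ be a closed variable of degree $2$. For $X\in D$, consider the dg modules
\[
\tilde X=X\otimes\Z[u]\in\mathcal D(\cC\otimes\Z[u]),\qquad
\pi X=X\otimes\Z[u^{\pm1}]\in\mathcal D(\cC\otimes\Z[u^{\pm1}]).
\]
Let $\cL$ and $\cR$ be the smallest strictly full triangulated subcategories that
contain all $\tilde X$ and all $\pi X$, respectively. Then $\cR$ is the \emph{root
category} of $\cA$, the triangulated hull of $D/[2]$ in the sense of \cite{Ke}. We
call the objects of $\cL$ \emph{lattices}. Inverting $u$ gives an exact functor
$\cL\to\cR$, written $M\mapsto\bar M$. Multiplication by $u$ is a natural map
$M\to M[2]$, which becomes invertible in $\cR$. By the Yoneda lemma,
\begin{equation}\label{homs}
\begin{aligned}
\Hom(\tilde X,\tilde Y[i])&=\bigoplus_{j\ge0}\Hom_D(X,Y[i-2j]),\\
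\Hom(\pi X,\pi Y[i])&=\bigoplus_{j\in\Z}\Hom_D(X,Y[i-2j]).
\end{aligned}
\end{equation}

\begin{lemma}\label{lattice}
\begin{enumerate}
\item For $M,N\in\cL$, the group $\Hom(M,N[i])$ is finite for all $i$, is zero for
$i\ll0$, and maps isomorphically to $\Hom(\bar M,\bar N[i])$ for $i\gg0$.
\item Up to isomorphism, every object and every exact triangle of $\cR$ comes from
$\cL$. In particular, $\cR$ has finite Hom sets.
\item There are cohomological functors $H^0:\cL\to\cA$ and $H^0:\cR\to\cA$ with the
following properties, where $H^i=H^0\circ[i]$. We have
$H^i\tilde X=\bigoplus_{j\ge0}H^{i-2j}X$ and
$H^i\pi X=\bigoplus_{j\in\Z}H^{i-2j}X$. For $M\in\cL$, we have $H^iM=0$ for $i\ll0$,
and there is a natural map $H^iM\to H^i\bar M$ that is invertible for $i\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for the generators by \eqref{homs}, and passes to cones by the five
lemma. It follows that
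\begin{equation}\label{colim}
\Hom(\bar M,\bar N)=\varinjlim_m\Hom(M,N[2m]).
\end{equation}
So every morphism between images of lattices is isomorphic to the image of a morphism
of lattices. This gives (2).

For (3), let $M/u^n$ be the cone of $u^n:M[-2n]\to M$, regarded as a $\cC$-module.
This construction is functorial on dg modules, so we obtain exact functors
$\cL\to\mathcal D(\cC)$ and morphisms of exact functors $M/u^{n+1}\to M/u^n$. We have
$\tilde X/u^n\cong\bigoplus_{0\le j<n}X[-2j]$, with the obvious projections. Hence
$M/u^n\in D$ for every lattice $M$. For fixed $i$, the inverse system $H^i(M/u^n)$ in
$\cA$ is eventually constant, since this holds for $M=\tilde X$ and passes to cones.
Define $H^iM$ to be its limit. This is a cohomological functor.

In the same way, $H^iM=0$ for $i\ll0$, and $u:H^iM\to H^{i+2}M$ is invertible for
$i\gg0$. Put $H^i\bar M=\varinjlim_mH^{i+2m}M$. By \eqref{colim} and (2), this defines
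a cohomological functor on $\cR$.
\end{proof}

For an object $X$ and a morphism $\delta$ of $\cR$, define elements of $K_0(\cA)$ by
\[
\hat X=[H^0X]-[H^1X],\qquad\rho_j(\delta)=[\im H^j(\delta)]\quad(j=0,1).
\]
Since $H^j$ extends to an exact functor on $\md\cR$, each $\rho_j$ is induced by a
homomorphism $K_0(\md\cR)\to K_0(\cA)$. Periodicity shows that $\hat X$ is additive on
exact triangles. Moreover,
\begin{equation}\label{euler}
\dim\Hom(X,Y)-\dim\Hom(X,Y[1])=\eu{\hat X}{\hat Y},
\end{equation}
because both sides are additive on triangles in each variable, and they agree on the
image of $\pi$. For a lattice $M$, we write $\hat M$ for the class of $\bar M$.

The Euler characteristics of a lattice diverge linearly, and we take their finite
parts. For $M,N\in\cL$ and $j=0,1$, put
\begin{align*}
h(M,N)&=\sum_{i\le2m}(-1)^i\dim\Hom(M,N[i])-m\eu{\hat M}{\hat N},\\
p_j(M)&=(-1)^j\Big(\sum_{i\le2m+j}(-1)^i[H^iM]-(m+1)\hat M\Big),\qquad s=p_0-p_1.
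\end{align*}
By Lemma \ref{lattice} and \eqref{euler}, these expressions are independent of $m$ for
$m\gg0$. Reindexing the sums gives
\begin{equation}\label{shift}
\begin{gathered}
h(M,N[2])=h(M[-2],N)=h(M,N)+\eu{\hat M}{\hat N},\\
p_j(M[2])=p_j(M)+(-1)^j\hat M,\qquad s(M[1])=-s(M)-\hat M.
\end{gathered}
\end{equation}
For $A\in\cA$ we have $p_j(\tilde A)=0$, and therefore
\begin{equation}\label{sval}
s(\tilde A[n])=(-1)^nn\,[A].
\end{equation}

Let $N'\to N\to N''\to N'[1]$ be an exact triangle of lattices, and let $\delta$ be the
image in $\cR$ of its last map. Truncate the associated long exact sequences in a high
degree, and apply Lemma \ref{lattice} to the last connecting map. For every lattice $M$
we obtain
\begin{equation}\label{defect}
\begin{aligned}
h(M,N')-h(M,N)+h(M,N'')&=l_\delta(\bar M),\\
h(N',M)-h(N,M)+h(N'',M)&=r_\delta(\bar M[1]),\\
p_j(N')-p_j(N)+p_j(N'')&=\rho_j(\delta).
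\end{aligned}
\end{equation}

The following lemma is used both to define the algebra and to prove its invariance.

\begin{lemma}\label{descent}
Let $\phi$ be a function from isomorphism classes of lattices to an abelian group.
Suppose that $\phi(M[2])=\phi(M)$, and that $\phi(N)=\phi(M)+\phi(T)$ for every exact
triangle $M\to N\to T\to M[1]$ with $\bar T=0$. Then $\phi(M)$ depends only on the
isomorphism class of $\bar M$.
\end{lemma}

\begin{proof}
By \eqref{colim}, an isomorphism $\bar M\to\bar N$ comes from a map $M\to N[2m]$, whose
cone $T$ satisfies $\bar T=0$. So it suffices to show that $\phi(T)=0$ for such $T$.

Let $T_0$ be the underlying $\cC$-module of $T$. By Lemma \ref{lattice}(1), the map
$u^n:T\to T[2n]$ is zero for large $n$, so $T_0$ is a direct summand of $T/u^n\in D$.
The bounded derived category of an abelian category is idempotent complete
(\cite{BaS}). Hence $T_0\cong X$ for some $X\in D$. The classical characteristic
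sequence of the endomorphism $u$,
\[
0\to T_0[-2]\otimes\Z[u]\xrightarrow{\,1\otimes u-u\otimes1\,}T_0\otimes\Z[u]\to T\to0,
\]
is an exact sequence of dg modules. It gives an exact triangle
$\tilde X[-2]\to\tilde X\to T\to\tilde X[-1]$. Thus
$\phi(T)=\phi(\tilde X)-\phi(\tilde X[-2])=0$.
\end{proof}

By \eqref{shift} and \eqref{defect}, the expression
\[
g(\bar M,\bar N)=h(M,N)+\tfrac12\eu{s(M)}{\hat N}-\tfrac12\eu{\hat M}{s(N)}
\]
satisfies the hypotheses of Lemma \ref{descent} in each variable. It therefore defines a
biadditive form on the split Grothendieck group of $\cR$. Lemma \ref{lattice}(2) and
\eqref{defect} now give, for every morphism $\delta$ and object $Z$ of $\cR$,
\begin{equation}\label{g}
g(\partial\delta,Z)=r_\delta(Z[1])-\tfrac12\eu{\rho(\delta)}{\hat Z},\qquad
g(Z,\partial\delta)=l_\delta(Z)+\tfrac12\eu{\hat Z}{\rho(\delta)},
\end{equation}
where $\rho=\rho_1-\rho_0$.

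\section{Double Hall algebras}

For $\alpha,\beta\in K_0(\cA)$ and objects $X=\bar M$, $Y=\bar N$ of $\cR$, put
\begin{equation}\label{w}
\begin{aligned}
w\big((\alpha,X),(\beta,Y)\big)
&=-g(X,Y)+\tfrac12\big(\eu{\hat X}{\hat Y}+\eu\alpha{\hat Y}-\eu{\hat X}\beta\big)\\
&=-h(M,N)+\tfrac12\big(\eu{\hat X}{\hat Y}+\eu{\alpha-s(M)}{\hat Y}
-\eu{\hat X}{\beta-s(N)}\big).
\end{aligned}
\end{equation}
Since $\partial\delta$ has class zero in $K_0(\cA)$, the identities \eqref{g} say that
$(K_0(\cA),\rho,w)$ is a weighting of $\cR$. We obtain a second weighting by taking the
group $K_0(\cA)^2$ and the homomorphism $(\rho_0,\rho_1)$, and pulling $w$ back along
$(\alpha_0,\alpha_1)\mapsto\alpha_1-\alpha_0$.

\begin{definition}
The \emph{double Hall algebra} $DH_\cA$ is the algebra of Proposition \ref{assoc} for the
first of these weightings, and $\tDH_\cA$ is the algebra for the second. In $DH_\cA$ we
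write
\[
k_\alpha=[\alpha,0],\qquad x_A^+=[0,\pi A],\qquad x_A^-=[0,\pi A[1]].
\]
\end{definition}

The elements $[\alpha,\alpha,0]$ are central in $\tDH_\cA$, and setting them equal to $1$
gives $DH_\cA$. In $DH_\cA$ we have
\begin{equation}\label{torus}
k_\alpha[\beta,Y]=v^{\eu\alpha{\hat Y}}[\alpha+\beta,Y],\qquad
[\beta,Y]k_\alpha=v^{-\eu{\hat Y}\alpha}[\alpha+\beta,Y].
\end{equation}

Suppose first that $\cA$ is hereditary. The reduced Drinfeld double is the algebra $U$
with generators $k_\alpha$ and $x_A^\pm$, subject to $k_0=x_0^\pm=1$ and
\begin{gather}
k_\alpha k_\beta=k_{\alpha+\beta},\qquad
k_\alpha x_A^\pm=v^{\pm(\eu\alpha A+\eu A\alpha)}x_A^\pm k_\alpha,\label{U1}\\
x_A^\pm x_B^\pm=\frac{v^{\eu AB}}{|\Hom(A,B)|}
\sum_{\delta\in\Ext^1(A,B)}x_{E_\delta}^\pm,\label{U2}\\
\sum_{f':B\to A}v^{\eu{\im f'}{B-A}}k_{\im f'}\,x^+_{\Coker f'}x^-_{\Ker f'}
=\sum_{f:A\to B}v^{\eu{\im f}{A-B}}k_{\im f}^{-1}\,x^-_{\Coker f}x^+_{\Ker f}.\label{U3}
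\end{gather}
This is the presentation of \cite[\S2]{BP}, with $x_A^+=|\Aut A|\,[A]\otimes1$ and
$x_A^-=|\Aut A|\,1\otimes[A]$. In the conventions of \cite{Cr} these elements carry an
extra factor $v^{-\eu AA}$, and \eqref{U3} is \cite[(4.5)--(4.6)]{Cr}, which precedes the
step corrected in \cite{BP}. For hereditary categories not covered by those papers, we
take this presentation as the definition of the double.

\begin{proposition}\label{her}
If $\cA$ is hereditary, then there is an isomorphism $U\to DH_\cA$ sending each generator
to the element with the same name.
\end{proposition}

\begin{proof}
Every object of $D$ is the direct sum of its shifted cohomology objects, so the essential
image of $\pi$ consists of the objects $\Theta(A,B)=\pi A\oplus\pi B[1]$. By
\eqref{homs}, any morphism $\pi C\to\Theta(A,B)$ with $C\in\cA$ lifts to a morphism
$C\to A\oplus B[1]$ in $D$. Its cone thus lies in the image of $\pi$, and by shifting the
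same holds for morphisms from $\pi C[1]$. By the octahedral axiom, each object of $\cR$ is
obtained from $0$ by finitely many such cones. So each object is of the form
$\Theta(A,B)$, and $A$ and $B$ are recovered as its $H^0$ and $H^1$.

From \eqref{homs} we compute
\begin{gather*}
h(\tilde A,\tilde B)=h(\tilde A[1],\tilde B[1])=\dim\Hom(A,B),\\
h(\tilde A,\tilde B[1])=-\eu AB,\qquad h(\tilde B[1],\tilde A)=0.
\end{gather*}
By \eqref{sval} and \eqref{w}, the exponent $w$ equals $\frac12\eu AB-\dim\Hom(A,B)$ in
the products $x_A^\pm x_B^\pm$, and equals $0$ in $x_A^+x_B^-$ and $x_B^-x_A^+$. We have
$\Hom(\pi A,\pi B[1])=\Ext^1(A,B)$, and these morphisms vanish on cohomology. This gives
\eqref{U2}, while \eqref{U1} follows from \eqref{torus}. Since
$\Hom(\pi A,\pi B[2])\cong\Hom(A,B)$, we also get
\begin{equation}\label{mixed}
\begin{aligned}
x_A^+x_B^-&=\sum_{f:A\to B}[-\im f,\ \Theta(\Ker f,\Coker f)],\\
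x_B^-x_A^+&=\sum_{f':B\to A}[\im f',\ \Theta(\Coker f',\Ker f')].
\end{aligned}
\end{equation}
A map $\Coker f'\to\Ker f'$ is the same thing as a map $f:A\to B$ with $ff'=0$ and
$f'f=0$, and similarly with $f$ and $f'$ interchanged. So by \eqref{torus} and
\eqref{mixed}, both sides of \eqref{U3} are equal to
\[
\sum_{ff'=0,\ f'f=0}\big[\im f'-\im f,\ \Theta(\Ker f/\im f',\ \Ker f'/\im f)\big].
\]
Hence the homomorphism $U\to DH_\cA$ exists.

For a non-zero morphism $\delta:X\to Y[1]$, the long exact sequences give
\[
|\End E_\delta|\le|\Hom(X\oplus Y,E_\delta)|<|\End(X\oplus Y)|.
\]
Put $\nu(A,B)=|\End\Theta(A,B)|$. It follows that $\nu(\Ker f,\Coker f)<\nu(A,B)$ for
$0\ne f:A\to B$. The term $f=0$ of \eqref{U3} is $x_B^-x_A^+$. By induction on $\nu$, this
product lies in the span of the monomials $k_\alpha x_{A'}^+x_{B'}^-$. Together with
\eqref{U1} and \eqref{U2}, this shows that these monomials span $U$. By \eqref{mixed}, the
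image of $k_\alpha x_A^+x_B^-$ is a non-zero multiple of $[\alpha,\Theta(A,B)]$ plus terms
with smaller $\nu$. These images form a basis of $DH_\cA$, so the homomorphism is
bijective.
\end{proof}

Now suppose that $\cA$ is $\mathbb F_q$-linear with enough projectives and finite global
dimension. Let $\cP$ be the category of projectives, $C_2(\cP)$ the exact category of
$\Z/2$-graded complexes over $\cP$, and $K_2(\cP)$ its homotopy category. Put
\[
w'(M,N)=\tfrac12\big(\eu{M^0}{N^0}+\eu{M^1}{N^1}\big)-\dim\Hom_{C_2(\cP)}(M,N).
\]
Bridgeland's algebra is obtained from the Hall algebra of $C_2(\cP)$, with product
\[
[M][N]=q^{w'(M,N)}\sum_{\delta\in\Ext^1(M,N)}[E_\delta],
\]
by inverting the acyclic complexes. Let $J_P^j$ be the complex with $P\in\cP$ in both
degrees, $d^j=1$ and $d^{j+1}=0$. We use two facts from \cite[\S3]{Br}. The acyclic
complexes are those isomorphic to some $J_P^0\oplus J_Q^1$, and
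$\Ext^1(M,N)=\Hom_{K_2(\cP)}(M,N[1])$. The reduced algebra is obtained by setting
$[J_P^0\oplus J_P^1]=1$.

\begin{proposition}\label{bri}
We have $\cR\simeq K_2(\cP)$ for a suitable enhancement. The assignment
$[M]\mapsto[\im d^0_M,\im d^1_M,M]$ defines an isomorphism from Bridgeland's algebra to
$\tDH_\cA$, and induces an isomorphism from the reduced algebra to $DH_\cA$.
\end{proposition}

\begin{proof}
Let $\cC$ be the dg category of bounded complexes over $\cP$. Complexes over $\cP$ equipped
with a closed endomorphism $u$ of degree $2$ form a pretriangulated dg category. It contains
$\cC\otimes\Z[u]$ and $\cC\otimes\Z[u^{\pm1}]$ as full dg subcategories, so we may realize
$\cL$ and $\cR$ in its homotopy category. Then $\cR$ is the triangulated subcategory of
$K_2(\cP)$ generated by $\cP$. A lattice $M$ becomes a bounded below complex, which agrees
with $\bar M$ in high degrees and, for $n\gg0$, with $M/u^n$ below any given degree. So the
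functors $H^i$ of Lemma \ref{lattice} are ordinary cohomology.

Objects of $\cR$ admit no non-zero homotopy classes of maps to acyclic complexes, so $\cR$
embeds fully in the $\Z/2$-graded derived category of $\cA$. Any $M\in C_2(\cP)$ is an
extension of two complexes with zero differential, namely $\Ker d$ and $M/\Ker d$. Both lie
in the essential image of $\cR$, because the global dimension is finite. Hence there is a
quasi-isomorphism $Q\to M$ with $Q\in\cR$. Its cone is acyclic, and thus contractible. This
proves that $\cR=K_2(\cP)$.

Write $x(M)=([\im d^0_M],[\im d^1_M],M)$. Let $0\to N\to L\to M\to0$ be an extension with
class $\delta$. The exact sequences
\[
0\to\Ker d_N^j\to\Ker d_L^j\to\Ker d_M^j\to\im H^j(\delta)\to0
\]
show that $x(L)=x(M)+x(N)+(\rho_0(\delta),\rho_1(\delta),-\partial\delta)$. To see that our
assignment is multiplicative, it therefore suffices to prove that
$w'(M,N)=w(x(M),x(N))$.

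The long exact sequences for $\Hom$ and $\Ext^1$ give
\begin{align*}
w'(Z,L)&=w'(Z,M)+w'(Z,N)+l_\delta(Z),\\
w'(L,Z)&=w'(M,Z)+w'(N,Z)+r_\delta(Z[1]).
\end{align*}
By \eqref{weight}, the difference $w'(M,N)-w(x(M),x(N))$ is thus additive on extensions in
each variable. From $\Hom(J_P^j,N)=\Hom(P,N^j)$ and $\Hom(M,J_P^j)=\Hom(M^{j+1},P)$ we get
\[
w'(J_P^j,N)=-\tfrac12(-1)^j\eu P{\hat N},\qquad w'(M,J_P^j)=\tfrac12(-1)^j\eu{\hat M}P,
\]
in agreement with \eqref{w}. So the difference vanishes when either argument is
contractible, and it descends to $K_0(\cR)$. That group is generated by the classes
$\pi P$ with $P\in\cP$. Since $h(\tilde P,\tilde Q)=\eu PQ$ and $s(\tilde P)=0$, both forms
take the value $-\frac12\eu PQ$ on $(\pi P,\pi Q)$. Hence the difference is zero.

The complexes $J_P^0$ and $J_P^1$ map to the invertible elements $[P,0,0]$ and $[0,P,0]$,
so the homomorphism extends to the localization. There $P\mapsto[J_P^j]$ extends to a
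homomorphism $\alpha\mapsto J^j_\alpha$ from $K_0(\cA)$ to the group of units, and these
units commute with each $[M]$ up to a scalar. Homotopy equivalent complexes become
isomorphic after adding contractible summands. So the localization is spanned by the
elements $J^0_\alpha J^1_\beta[M]$, with one $M$ from each homotopy class. Up to non-zero
scalars, these map bijectively to the basis of $\tDH_\cA$. Finally,
$[J_P^0\oplus J_P^1]$ maps to $[P,P,0]$, which gives the statement about reduced algebras.
\end{proof}

\section{Proof of Theorem 1}

Let $\cC$ and $\cC'$ be enhancements of $D^b(\cA)$ and $D^b(\cB)$, and let
$F:\cC\to\cC'$ be a dg functor that is fully faithful on $H^0$. Derived extension of scalars
gives exact functors between the categories of lattices and between the root categories. We
denote these, and the map $K_0(\cA)\to K_0(\cB)$, by $F$ as well. They satisfy
$F\tilde X\cong\widetilde{FX}$ and $F\bar M\cong\overline{FM}$. By \eqref{homs} and the five
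lemma they are fully faithful, and they are equivalences if $F$ is a quasi-equivalence.

We have $\widehat{FM}=F\hat M$, since this holds on generators. Consequently $F$ preserves
the Euler form and the form $h$. It need not preserve the functions $p_j$, which depend on
the heart. The next proposition corrects for this.

\begin{proposition}\label{functor}
The assignment
\begin{equation}\label{Fstar}
[\alpha_0,\alpha_1,\bar M]\mapsto[\alpha_0',\alpha_1',F\bar M],\qquad
\alpha_j'=F\big(\alpha_j+p_j(M)\big)-p_j(FM),
\end{equation}
is a well-defined homomorphism $\tDH_\cA\to\tDH_\cB$. It induces the homomorphism
\begin{equation}\label{Fred}
F_*:DH_\cA\to DH_\cB,\qquad[\alpha,\bar M]\mapsto[F(\alpha-s(M))+s(FM),\,F\bar M].
\end{equation}
Both maps are injective if $F$ is injective on $K_0(\cA)$, and bijective if $F$ is a
quasi-equivalence.
\end{proposition}

\begin{proof}
Put $e_j(M)=Fp_j(M)-p_j(FM)$. By \eqref{shift}, $e_j(M[2])=e_j(M)$. By \eqref{defect},
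$e_j$ is additive on triangles whose third term vanishes in $\cR$. Lemma \ref{descent} shows
that $e_j(M)$ depends only on $\bar M$. So we may regard $e_j$ as a function on $\cR$, and
\eqref{Fstar} is well defined.

We have $\alpha_1'-\alpha_0'-s(FM)=F(\alpha_1-\alpha_0-s(M))$. By the second line of
\eqref{w}, the assignment therefore preserves $w$. Next, $F$ is a bijection from
$\Hom(X,Y[1])$ to $\Hom(FX,FY[1])$, and $E_{F\delta}\cong FE_\delta$. Lifting the triangle of
$\delta$ to $\cL$ and applying \eqref{defect} for both $\cA$ and $\cB$, we get
\[
F\rho_j(\delta)+e_j(E_\delta)=e_j(X)+e_j(Y)+\rho_j(F\delta).
\]
This says that the term of \eqref{prod} indexed by $\delta$ is sent to the term indexed by
$F\delta$ in the product of the images. Hence \eqref{Fstar} is a homomorphism. The remaining
assertions can be read off from its effect on the bases.
\end{proof}

To pass to an arbitrary exact equivalence, we use a theorem of Canonaco, Neeman and Stellari
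(\cite[Theorem A]{CNS}, in the semi-strong form stated in the introduction of that paper; see
also \cite{An}). It says that if $\cB$ is abelian and $\Phi_i:H^0(\cC_i)\to D^b(\cB)$,
$i=1,2$, are two enhancements, then $\cC_1$ and $\cC_2$ are joined by a zigzag of
quasi-equivalences that sends each object $X$ to an object isomorphic to
$\Phi_2^{-1}\Phi_1X$.

Let $F:D^b(\cA)\to D^b(\cB)$ be an exact equivalence. Through $F$, the dg category $\cC$
becomes a second enhancement of $D^b(\cB)$. So there is a zigzag from $\cC$ to $\cC'$ that
agrees with $F$ on isomorphism classes of objects, and hence on $K_0$. Regard each
intermediate dg category as an enhancement of $D^b(\cB)$, and apply Proposition
\ref{functor} to each arrow. This gives the isomorphisms of part (1). Taking $F$ to be the
identity shows that our algebras are independent of the enhancement.

Formula \eqref{Fred} is compatible with composition and inversion. So for $X\in D^b(\cA)$ the
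resulting isomorphism satisfies
\[
F_*[\alpha,\pi X]=[F(\alpha-s(\tilde X))+s(\widetilde{FX}),\ \pi FX].
\]
In particular $F_*(k_\alpha)=k_{F\alpha}$. If $FA\cong B[n]$ and $\epsilon=(-1)^n$, then
\eqref{sval} gives
\[
F_*(x_A^+)=[\epsilon nB,\ \pi B[n]],\qquad F_*(x_A^-)=[-\epsilon nB,\ \pi B[n+1]].
\]
By \eqref{torus}, this is \eqref{formula}. Parts (2) and (3) are Propositions \ref{her} and
\ref{bri}, and Theorem \ref{main} is proved. \qed

\section{Finite-dimensional algebras and tilting complexes}

By Rickard's theorem (\cite{Ric}), two finite-dimensional algebras are derived equivalent
exactly when one is the endomorphism algebra of a tilting complex over the other. Parts (1)
and (3) of Theorem \ref{main} give the following, which for tilting modules is due to Gorsky
(\cite{Go1}).

\begin{corollary}
Let $R$ be a finite-dimensional $\mathbb F_q$-algebra of finite global dimension, and let
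$R'$ be the endomorphism algebra of any tilting complex over $R$. Then Bridgeland's algebras
of $R$ and $R'$ are isomorphic, and so are their reduced versions.
\end{corollary}

Here $R'$ has finite global dimension because this property is a derived invariant.
Similarly, if $R$ is derived equivalent to a hereditary abelian category, then its reduced
Bridgeland algebra is the reduced Drinfeld double of that category. For equivalences given by
a tilting object, such as those between canonical algebras and weighted projective lines,
this recovers a result of Lu and Peng (\cite{LP}).

\section{Coherent sheaves in higher dimension}

Let $X$ be a smooth projective variety over $\mathbb F_q$. Then $\Coh(X)$ is Ext-finite, and
we write $DH_X$ for its double Hall algebra. When $\dim X\ge2$, this category is not
hereditary and does not have enough projectives, so neither the Drinfeld double nor
Bridgeland's construction applies to it.

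\begin{corollary}
Derived equivalent smooth projective varieties over $\mathbb F_q$ have isomorphic double Hall
algebras. If $D^b(\Coh(X))\simeq D^b(\md R)$ for a finite-dimensional $\mathbb F_q$-algebra $R$
of finite global dimension, then $DH_X$ is isomorphic to the reduced Bridgeland algebra of $R$.
\end{corollary}

By Mukai's equivalence (\cite{Mu}), the first statement applies to an abelian variety of any
dimension and its dual. By Beilinson's equivalence (\cite{Be}), the second identifies
$DH_{\mathbb P^n}$ with the reduced Bridgeland algebra of
$\End(\mathcal O\oplus\cdots\oplus\mathcal O(n))$. For $n=1$ this is the isomorphism between
the doubles of $\mathbb P^1$ and of the Kronecker quiver discussed in \cite[\S8]{Cr}.

Proposition \ref{functor} also applies to functors that are not equivalences. Let
$f:X'\to X$ be a projective bundle, or a blow-up along a smooth center. Pullback of complexes
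of vector bundles lifts $Lf^*$ to a dg functor. Since $Rf_*Lf^*\cong\mathrm{id}$, the functor
$Lf^*$ is fully faithful and injective on $K_0$. We obtain an embedding of algebras
$DH_X\hookrightarrow DH_{X'}$.

\begin{thebibliography}{CNS}
\bibitem[An]{An} B. Antieau, \emph{On the uniqueness of $\infty$-categorical enhancements of
triangulated categories}, arXiv:1812.01526.
\bibitem[BaS]{BaS} P. Balmer, M. Schlichting, \emph{Idempotent completion of triangulated
categories}, J. Algebra 236 (2001).
\bibitem[Be]{Be} A. Beilinson, \emph{Coherent sheaves on $\mathbb P^n$ and problems of linear
algebra}, Funct. Anal. Appl. 12 (1978).
\bibitem[Br]{Br} T. Bridgeland, \emph{Quantum groups via Hall algebras of complexes}, Ann. of
Math. 177 (2013).
\bibitem[BP]{BP} I. Burban, D. Perniok, \emph{Double Hall algebras and derived equivalences
revisited}, arXiv:2608.24331.
\bibitem[BS]{BS} I. Burban, O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I},
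Duke Math. J. 161 (2012).
\bibitem[CNS]{CNS} A. Canonaco, A. Neeman, P. Stellari, \emph{Uniqueness of enhancements for
derived and geometric categories}, Forum Math. Sigma 10 (2022); arXiv:2101.04404.
\bibitem[CLR]{CLR} J. Chen, M. Lu, S. Ruan, \emph{Derived Hall algebras of root categories},
arXiv:2303.01670.
\bibitem[Cr]{Cr} T. Cramer, \emph{Double Hall algebras and derived equivalences}, Adv. Math.
224 (2010); arXiv:0809.3470.
\bibitem[Go1]{Go1} M. Gorsky, \emph{Semi-derived Hall algebras and tilting invariance of
Bridgeland--Hall algebras}, arXiv:1303.5879.
\bibitem[Go2]{Go2} M. Gorsky, \emph{Semi-derived and derived Hall algebras for stable
categories}, arXiv:1409.6798.
\bibitem[GH]{GH} M. Gorsky, F. Haiden, \emph{Counting in Calabi--Yau categories, with
applications to Hall algebras and knot polynomials}, arXiv:2409.10154.
\bibitem[Gr]{Gr} J. A. Green, \emph{Hall algebras, hereditary algebras and quantum groups},
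Invent. Math. 120 (1995).
\bibitem[Ke]{Ke} B. Keller, \emph{On triangulated orbit categories}, Doc. Math. 10 (2005).
\bibitem[LP]{LP} M. Lu, L. Peng, \emph{Semi-derived Ringel--Hall algebras and Drinfeld double},
Adv. Math. 383 (2021).
\bibitem[Mu]{Mu} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to
Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem[Ne]{Ne} A. Neeman, \emph{Triangulated categories}, Ann. of Math. Studies 148, 2001.
\bibitem[PX]{PX} L. Peng, J. Xiao, \emph{Triangulated categories and Kac--Moody algebras},
Invent. Math. 140 (2000).
\bibitem[Ric]{Ric} J. Rickard, \emph{Morita theory for derived categories}, J. London Math.
Soc. 39 (1989).
\bibitem[Ri]{Ri} C. M. Ringel, \emph{Hall algebras and quantum groups}, Invent. Math. 101
(1990).
\bibitem[Sc]{Sc} O. Schiffmann, \emph{Lectures on Hall algebras}, arXiv:math/0611617.
\bibitem[SV]{SV} B. Sevenhant, M. Van den Bergh, \emph{On the double of the Hall algebra of a
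quiver}, J. Algebra 221 (1999).
\bibitem[To]{To} B. To\"en, \emph{Derived Hall algebras}, Duke Math. J. 135 (2006).
\bibitem[X]{X} J. Xiao, \emph{Drinfeld double and Ringel--Green theory of Hall algebras},
J. Algebra 190 (1997).
\bibitem[XX]{XX} J. Xiao, F. Xu, \emph{Hall algebras associated to triangulated categories},
Duke Math. J. 143 (2008).
\bibitem[XY]{XY} J. Xiao, S. Yang, \emph{BGP-reflection functors and Lusztig's symmetries: a
Ringel--Hall algebra approach to quantum groups}, J. Algebra 241 (2001).
\bibitem[XC]{XC} F. Xu, X. Chen, \emph{Hall algebras for odd periodic triangulated categories},
arXiv:1001.4353.
\bibitem[Ya]{Ya} S. Yanagida, \emph{A note on Bridgeland's Hall algebra of two-periodic
complexes}, arXiv:1207.0905.
\bibitem[Zh]{Zh} H. Zhang, \emph{Hall algebras associated to root categories},
arXiv:2210.12351.
\end{thebibliography}
\end{document}
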